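# Specht modules, frames, and Oliveira's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the least eigenvalue of the interchange Laplacian on a Specht module $V_\tau$ equals, up to universal constants, the least Dirichlet energy of a unit-norm frame with spectrum $\tau$. This has two consequences. First, least eigenvalues are monotone in the dominance order up to a polylogarithmic factor, improving Alon's factor $n^3$. Second, Oliveira's conjecture on the mixing time of the interchange process and the Hermon–Salez comparison conjecture hold on every weighted graph.

## 1. Introduction

Let $G$ be a graph on $[n]$, $n\ge2$, with weights $w_{ij}=w_{ji}\ge0$ and $w_{ii}=0$. The interchange process has generator $-L_G$, where
$$L_G=\sum_{i<j}w_{ij}\,(I-(ij)).$$
Let $\lambda(G,\tau)$ be the least eigenvalue of $L_G$ on the Specht module $V_\tau$. Then $\gamma=\lambda(G,[n-1,1])$ is the spectral gap of the ordinary graph Laplacian. The letters $c,C$ denote positive universal constants.

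### Previous results

Caputo, Liggett and Richthammer [CLR] proved that $\lambda(G,\tau)\ge\gamma$ for $\tau\ne[n]$. Exact monotonicity of $\lambda(G,\cdot)$ in the dominance order is false [AK1, SST]. Alon [A] showed that $\lambda(G,\tau)$ is at least a fixed positive multiple of $\lambda(G,\sigma)$ for all $G$ exactly when $\sigma\trianglerighteq\tau$. In that case he proved
$$\lambda(G,\tau)\ge n^{-3}\lambda(G,\sigma),$$
and he conjectured that $n^{-3}$ can be replaced by $2/3$.

Oliveira [O] conjectured that the mixing time of the interchange process is $O(\gamma^{-1}\log n)$. Hermon and Salez [HS] made the stronger conjecture $L_{K_n}\le C(n/\gamma)L_G$, and proved it for products of graphs of fixed size. Alon and Kozma [AK2] proved it for regular graphs on which the random walk mixes in time $O(1/\gamma)$.

For general graphs, the best bounds I know are those of [A], which use the comparison principle of Hermon, Kozma and Salez [HKS]:

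- $\lambda(G,\tau)\ge c(n-\tau_1)\gamma$ when $\tau_1\ge n/2$, with a loss of $\log n$ for the other partitions.
- The mixing time is $O(\gamma^{-1}\log^2 n)$.

Oliveira's conjecture is derived in [A] only under the $2/3$ conjecture.

### New results

**Theorem 1.** For every weighted graph $G$ and all partitions $\sigma\trianglerighteq\tau$ of $n$,
$$\lambda(G,\tau)\ge \frac{c}{(\log n)^{19}}\,\lambda(G,\sigma).$$

Put $c_0=1/400000$.

**Theorem 2.** Let $G$ be a connected weighted graph.

1. For every $\tau\vdash n$, we have $\lambda(G,\tau)\ge \frac{c_0}{2}(n-\tau_1)\gamma$.
2. In every unitary representation of $\mathfrak S_n$, we have $L_G\ge \frac{c_0\gamma}{2n}L_{K_n}$.
3. The total-variation mixing time of the interchange process, at distance $1/4$, is at most $\log(5n^2)/(c_0\gamma)$.

Parts 2 and 3 are the Hermon–Salez and Oliveira conjectures. All three parts are sharp up to the constant for $G=K_n$.

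Both theorems rest on a description of $\lambda(G,\tau)$ that involves no representation theory. For nonzero vectors put
$$s(x,y)=1-\frac{|\langle x,y\rangle|^2}{|x|^2|y|^2}.$$
If $\tau$ has $d$ rows, a *$\tau$-frame* is a family of unit vectors $v_1,\dots,v_n\in\mathbb C^d$ with $\sum_jv_jv_j^*=\operatorname{diag}(\tau)$. Define
$$\mathcal E(v)=\sum_{i<j}w_{ij}\,s(v_i,v_j),\qquad \mathcal F(G,\tau)=\min_{\tau\text{-frames }v}\mathcal E(v).$$

**Theorem 3.** For all $G$ and $\tau$,
$$c_0\,\mathcal F(G,\tau)\le\lambda(G,\tau)\le2\,\mathcal F(G,\tau).$$

The constant $2$ is attained at $\tau=[1^n]$. I have not optimized $c_0$ or the exponent $19$. I do not prove the $2/3$ conjecture. By Theorem 3, its version with an unspecified universal constant is equivalent to the same statement for $\mathcal F$.

Sections 3 and 4 prove the lower bound in Theorem 3 and then Theorem 2, without using the octopus inequality of [CLR]. Section 5 proves the upper bound. Sections 6 and 7 prove Theorem 1.

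## 2. Preliminaries

Inner products are linear in the first argument. For unit vectors,
$$s(x,y)=\tfrac12\|xx^*-yy^*\|_{\rm HS}^2\le|x-y|^2.$$
In particular, $\sqrt s$ satisfies the triangle inequality. In dimension at least two, any two unit vectors can be written, up to phases, as
$$\cos\theta\,e\pm\sin\theta\,e',\qquad e,e'\text{ orthonormal},\quad0\le\theta\le\pi/4.\tag{1}$$
Then $s=\sin^22\theta$, and their symmetrized tensor product is $\cos^2\theta\,e\otimes e-\sin^2\theta\,e'\otimes e'$.

We use the Schur–Horn theorem [H] in the following form. If positive numbers $m_k$ are majorized by a partition $\sigma$ with $d$ rows, then there are real unit vectors $t_k\in\mathbb R^d$ with $\sum m_kt_kt_k^*=\operatorname{diag}(\sigma)$. In particular, frames exist.

Let $r_1,r_2,\dots$ be the column lengths of $\tau$, and let $T$ be a bijective filling of $\tau$ by $[n]$. Given vectors $v_1,\dots,v_n$, form for each $k$ the determinant of the first $r_k$ coordinates of the vectors indexed by column $k$ of $T$. Let $\Delta_T(v)$ be the product of these determinants. The multilinear forms $\Delta_T$ are the polytabloids. Their span, with $\mathfrak S_n$ permuting the arguments, is $V_\tau$.

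For a matrix $b$, let $p_\tau(b)$ be the product of its leading principal minors of orders $r_1,r_2,\dots$. If $b_{ac}=0$ whenever $\tau_a>\tau_c$, then
$$\Delta_T(bv_1,\dots,bv_n)=p_\tau(b)\,\Delta_T(v).\tag{2}$$
This includes all lower triangular $b$. Note that $\frac{d}{dt}p_\tau(I+t\xi)|_{t=0}=\sum_a\tau_a\xi_{aa}$. These facts also hold for vectors in $\mathbb C^n$, with $\tau$ padded by zeros.

## 3. The lower bound in Theorem 3

We regard an eigenvector as a multilinear form and evaluate the eigenvalue equation at a point where the form is largest. The gain comes from the following lemma. It quantifies the fact that a nonzero symmetric complex trilinear form attains its norm only at collinear vectors [HKWGG, CR].

**Lemma 4.** Let $p$ be a symmetric trilinear form on a complex Hilbert space, with $|p(x,y,z)|\le|x||y||z|$. Then for unit vectors $x,y,z$,
$$|p(x,y,z)|^2\le1-s(x,y)/21.$$

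*Proof.* Extending $p$ by zero, assume that the dimension is at least three. Let $e_1,e_2$ be orthonormal, and write $p_{ab}=p(e_a,e_b,\cdot)$ and $p_{abc}=p(e_a,e_b,e_c)$. Choose a unit vector $e_3\perp e_1,e_2$ with
$$\|p_{12}\|^2=|p_{112}|^2+|p_{122}|^2+|p_{123}|^2.$$
Average the inequality $\|p(u,u,\cdot)\|^2\le17^2$ over $u=\sqrt8\,\omega_1e_1+\sqrt8\,\omega_2e_2+\omega_3e_3$, with independent uniform phases $\omega_a$. This gives
$$289\ge64(\|p_{11}\|^2+\|p_{22}\|^2)+256\|p_{12}\|^2+32(\|p_{13}\|^2+\|p_{23}\|^2)\ge320\|p_{12}\|^2.$$

Write $x,y$ as in (1), and put $a=p(e,e,\cdot)$ and $a'=p(e',e',\cdot)$. Taking $e_{1,2}=(e\pm e')/\sqrt2$ gives
$$-\operatorname{Re}\langle a,a'\rangle\le\tfrac14\|a-a'\|^2\le\tfrac{289}{320}.$$
Hence
$$|p(x,y,z)|^2\le\|\cos^2\theta\,a-\sin^2\theta\,a'\|^2\le1-\tfrac{31}{160}\cos^2\theta\sin^2\theta=1-\tfrac{31}{640}s(x,y).\qquad\square$$

We now prove that $c_0\mathcal F\le\lambda$. The case $d=1$ is trivial, so let $d\ge2$.

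**A comparison operator.** Put $W_i=\sum_jw_{ij}$. The edges with $w_{ij}>\frac12\max(W_i,W_j)$ form a matching $M$. Let $\Pi_{ijk}$ be the average of the six permutations of $\{i,j,k\}$, and set
$$L'=\sum_{i:\,W_i>0}\ \sum_{j\ne k}\frac{w_{ij}w_{ik}}{W_i}(I-\Pi_{ijk})+75\sum_{ij\in M}w_{ij}(I-(ij)).$$
The inner sum runs over ordered pairs. Checking the three irreducible representations of $\mathfrak S_3$ shows that $I-\Pi_{ijk}\le2I-(ij)-(ik)$. Thus $L'\le79L_G$. So $L'$ has an eigenvector $f\in V_\tau$ with eigenvalue $\lambda'\le79\lambda(G,\tau)$.

Put $\eta=1/504$ and
$$N(v)^2=\prod_j|v_j|^2\prod_{ij\in M}\bigl(1+\eta\,s(v_i,v_j)\bigr).$$
Choose unit vectors $v_j\in\mathbb C^d$ maximizing $|f|/N$, and scale $f$ so that $f(v)=1$. Then
$$|f(v')|\le N(v')/N(v)\quad\text{for all }v'.\tag{3}$$
Write $s_{ij}=s(v_i,v_j)$. Put $\hat s_i=s_{ij}$ if $ij\in M$, and $\hat s_i=0$ if $i$ is unmatched. By the definition of $M$,
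$$\sum_iW_i\hat s_i\le4\sum_{ij\in M}w_{ij}s_{ij}.\tag{4}$$

**Matched pairs.** Let $ij\in M$, and write $v_i,v_j$ as in (1). Apply (3) with both vectors replaced by $e$, and then with both replaced by $e'$. This gives $\frac12|(f+(ij)f)(v)|\le(1+\eta s_{ij})^{-1/2}$, so
$$\operatorname{Re}\,(f-(ij)f)(v)\ge\tfrac23\eta s_{ij}.\tag{5}$$

**Triples.** Fix $T=\{i,j,k\}$, and let $T^+$ be $T$ together with the partners in $M$ of its elements. Define a Hilbert norm by $|x|_*^2=|x|^2(1+2\eta\,s(x,v_i))$. We have
$$1+\eta\,s(x,y)\le(1+2\eta\,s(x,v_i))(1+2\eta\,s(y,v_i)).$$
Fix the arguments of $f$ outside $T$ at their values in $v$. By (3), the resulting trilinear form has norm at most $\prod_{l\in T^+\setminus T}|v_l|_*$ with respect to $|\cdot|_*$. The same holds for its symmetrization.

Put $S=s_{ij}+s_{ik}$ and $R=\hat s_i+\hat s_j+\hat s_k$. Then $\sum_{l\in T^+}s_{il}\le3S+2R$. Passing to the new norm does not decrease $s(v_i,\cdot)$. So Lemma 4 gives
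$$|\Pi_{ijk}f(v)|\le(1-S/42)^{1/2}\prod_{l\in T^+}|v_l|_*\le e^{-S/168+2\eta R}\le1-\frac S{336}+4\eta R.\tag{6}$$

Sum (6) with the coefficients in $L'$. The weighted sum of the quantities $S$ is
$$2\sum_{i,j}w_{ij}(1-w_{ij}/W_i)s_{ij}\ge\sum_{ij\notin M}w_{ij}s_{ij}.$$
The triples containing a vertex $l$ have total coefficient at most $3W_l$. Together with (4) and (5), this yields
$$\lambda'=\operatorname{Re}L'f(v)\ge\frac1{336}\sum_{ij\notin M}w_{ij}s_{ij}+(50-48)\eta\sum_{ij\in M}w_{ij}s_{ij}\ge\frac{\mathcal E(v)}{336}.$$

**The maximizer is close to a $\tau$-frame.** This step is the usual moment-map computation for highest weight vectors. Replace every $v_j$ by $(I+t\xi)v_j$, with $\xi$ complex lower triangular and $t$ real. The factor of $N^2$ belonging to $ij\in M$ is $|v_i|^2|v_j|^2+\eta|v_i\wedge v_j|^2$. So the derivative of $\log N$ at $t=0$ is $\operatorname{Re}\operatorname{Tr}(\xi\mu)$, where
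$$\mu=\sum_{j\text{ unmatched}}v_jv_j^*+\sum_{ij\in M}\frac{v_iv_i^*+v_jv_j^*+\eta s_{ij}(ee^*+e'e'^*)}{1+\eta s_{ij}}.$$
Here $e,e'$ come from (1) for the pair $ij$.

By (2) and maximality, $\operatorname{Re}\operatorname{Tr}\xi(\mu-\operatorname{diag}\tau)=0$ for all such $\xi$. Since $\mu$ is Hermitian, $\mu=\operatorname{diag}\tau$.

The summand for $ij\in M$ equals $v_i'v_i'^*+v_j'v_j'^*$, where $v_i',v_j'$ are given by (1) with the angle $\theta'\ge\theta$ defined by $\cos2\theta'=\cos2\theta/(1+\eta s_{ij})$. Leaving unmatched vectors unchanged, we obtain a $\tau$-frame $v'$. For matched $i$,
$$s(v_i,v_i')\le\sin^2\theta'\le\tfrac12\sin^22\theta'\le\hat s_i.$$
The triangle inequality and (4) give $\mathcal E(v')\le3\mathcal E(v)+3\sum_iW_i\hat s_i\le15\mathcal E(v)$. Hence
$$\mathcal F(G,\tau)\le15\cdot336\cdot79\,\lambda(G,\tau)\le\lambda(G,\tau)/c_0.\qquad\square$$

## 4. Proof of Theorem 2

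Let $v$ be a $\tau$-frame. Apply the Poincaré inequality of $G$ to the matrix-valued function $j\mapsto v_jv_j^*$, whose mean is $\operatorname{diag}(\tau)/n$. This gives
$$\mathcal E(v)\ge\frac\gamma{2n}\Bigl(n^2-\sum_a\tau_a^2\Bigr).$$
Part 1 follows from Section 3, because $\sum\tau_a^2\le n\tau_1$.

By Frobenius' formula [DS], $L_{K_n}$ acts on $V_\tau$ as the scalar
$$\sum_{a<b}\tau_a\tau_b+\sum_{a<b}\tau_b\le n^2-\sum_a\tau_a^2.$$
This proves part 2.

For part 3, use the upper bound lemma of [DS] and the standard estimate $\sum_{\tau_1=n-k}(\dim V_\tau)^2\le\binom nk^2k!\le n^{2k}$. The total-variation distance $\delta(t)$ at time $t$ satisfies
$$4\delta(t)^2\le\sum_{\tau\ne[n]}(\dim V_\tau)^2e^{-2t\lambda(G,\tau)}\le\sum_{k\ge1}\bigl(n^2e^{-c_0\gamma t}\bigr)^k.$$
At $t=\log(5n^2)/(c_0\gamma)$, the right side equals $1/4$. $\square$

## 5. The upper bound in Theorem 3

Put $F(v)=(\Delta_T(v))_T$. Permuting the arguments permutes the coordinates of $F$. The values of $F$ span the dual of $V_\tau$, which is isomorphic to $V_\tau$. We use these values, known in physics as Gutzwiller-projected states, as trial vectors.

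**The energy of a trial vector.** Suppose $F=F(v)\ne0$. Let $F^{ij}$ be the value of $F$ after $v_j$ is replaced by $v_i$. Define
$$Y_{ij}=\frac{\langle F^{ij},F\rangle}{\|F\|^2},\qquad H(Y)=\sum_{i<j}w_{ij}(1-Y_{ij}Y_{ji}).$$
Note that $Y_{jj}=1$. We claim that
$$\lambda(G,\tau)\le2\operatorname{Re}H(Y).\tag{7}$$

The polynomial $p_\tau$ on Hermitian $d\times d$ matrices is hyperbolic of degree $n$, and its hyperbolicity cone is the positive definite cone. Let $Q(A_1,\dots,A_n)=\partial_{t_1}\cdots\partial_{t_n}p_\tau(\sum t_jA_j)$. The Alexandrov–Fenchel inequality for hyperbolic polynomials [G] states that, for $A_j$ in the closed cone,
$$Q(A_1,A_2,A_3,\dots)^2\ge Q(A_1,A_1,A_3,\dots)\,Q(A_2,A_2,A_3,\dots).$$
By Cauchy–Binet, $Q(v_1v_1^*,\dots,v_nv_n^*)=\|F(v)\|^2/\prod_kr_k!$. Hence $\|F^{ij}\|\|F^{ji}\|\le\|F\|^2$.

Both $F^{ij}$ and $F^{ji}$ are fixed by the projection $\Pi=(I+(ij))/2$. Therefore $|Y_{ij}Y_{ji}|\le\|\Pi F\|^2/\|F\|^2$. Since $I-(ij)=2(I-\Pi)$, the Rayleigh quotient of $F$ is at most $2\operatorname{Re}H(Y)$. This proves (7).

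**Trial vectors from Hermitian matrices.** Let $\Sigma$ be $\operatorname{diag}\tau$, padded with zeros to size $n$. Let $\mathcal O$ be its unitary conjugacy class and $\mathcal O_{\mathbb C}$ its $GL_n(\mathbb C)$ conjugacy class. The set
$$Z=\{X\in\mathcal O:X_{jj}=1\text{ for all }j\}$$
consists of the Gram matrices of $\tau$-frames. Thus $\min_ZH=\mathcal F(G,\tau)$.

For $X=U\Sigma U^*\in\mathcal O$, take $v_j$ to be the $j$th row of $U$. By (2), both the condition $F(v)\ne0$ and the matrix $Y$ depend only on $X$. So $Y(X)$ is a smooth function on an open set $\mathcal U\subseteq\mathcal O$. We need two facts.

*(a) $Z\subseteq\mathcal U$.* Let $U_k$ consist of the first $r_k$ columns of $U$, so that $X=\sum_kU_kU_k^*$. For $X\in Z$ and any set $S$ of rows,
$$|S|=\sum_k\|U_k|_S\|_{\rm HS}^2\le\sum_k\operatorname{rank}(U_k|_S).$$
By the matroid partition theorem [EF], these inequalities imply that $[n]$ splits into sets $S_k$ such that the rows of $U_k|_{S_k}$ are independent. Since $\sum r_k=n$, we have $|S_k|=r_k$. So some $\Delta_T(v)$ is nonzero.

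*(b) The segment from $X$ to $Y(X)$ lies in $\mathcal O_{\mathbb C}$.* By multilinearity, for every matrix $B$,
$$\frac{d}{dt}\Big|_{t=0}\frac{\langle F((I+tB)U),F(U)\rangle}{\|F(U)\|^2}=\operatorname{Tr}(BY).$$
Take $B=U\xi U^*$, where $\xi_{ca}=0$ whenever $\tau_a>\tau_c$. Then (2) gives $\operatorname{Tr}(\xi U^*YU)=\operatorname{Tr}(\xi\Sigma)$. Thus $(U^*YU-\Sigma)_{ac}=0$ unless $\tau_a>\tau_c$. In the basis $U$, every point of the segment is block triangular with the same distinct scalar diagonal blocks as $\Sigma$. It is therefore conjugate to $\Sigma$.

**A contour deformation.** Fix $0<t<1$. Choose a smooth function $\psi:\mathcal O\to[0,t]$, supported in $\mathcal U$ and equal to $t$ on $Z$. By (b), the map
$$\Gamma(X)=X+\psi(X)(Y(X)-X)$$
is homotopic in $\mathcal O_{\mathbb C}$ to the inclusion of $\mathcal O$.

Let $\Omega$ be the top exterior power of the Kirillov symplectic form on $\mathcal O_{\mathbb C}$. It is a holomorphic form of top degree. Up to a nonzero constant, it restricts to a volume form on the compact manifold $\mathcal O$.

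Put $H_k(Y)=H(Y)+k\sum_j(Y_{jj}-1)^2$. The form $e^{-\beta H_k}\Omega$ is holomorphic of top degree, hence closed. By Stokes' theorem,
$$\int_{\mathcal O}e^{-\beta H_k}\,\Omega=\int_{\mathcal O}e^{-\beta H_k\circ\Gamma}\,\Gamma^*\Omega.$$
The function $H_k$ is real on $\mathcal O$. As $\beta\to\infty$, the left side therefore has modulus $\exp(-\beta\min_{\mathcal O}H_k+o(\beta))$. The right side is $O(\exp(-\beta\min_{\mathcal O}\operatorname{Re}H_k\circ\Gamma))$. Hence
$$\min_{\mathcal O}\operatorname{Re}H_k\circ\Gamma\le\min_{\mathcal O}H_k\le\mathcal F(G,\tau).$$

The number $\Gamma(X)_{jj}-1=(1-\psi(X))(X_{jj}-1)$ is real, and $1-\psi\ge1-t$. So as $k\to\infty$, the minimizers on the left accumulate at some $X\in Z$ with
$$\operatorname{Re}H\bigl((1-t)X+tY(X)\bigr)\le\mathcal F(G,\tau).$$
Let $t\to1$. By compactness, some $X\in Z$ has $\operatorname{Re}H(Y(X))\le\mathcal F(G,\tau)$. Now (7) completes the proof of Theorem 3. $\square$

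## 6. Two geometric lemmas

The first lemma is a Lipschitz substitute for placing vectors in radial isotropic position [F].

**Lemma 5.** Let $\sigma\vdash n$ have $d$ rows, and let $K\ge1$. Suppose unit vectors $v_1,\dots,v_n\in\mathbb C^d$ satisfy
$$\operatorname{Tr}(P\operatorname{diag}\sigma)\le\sum_j\min(1,K|Pv_j|^2)\tag{8}$$
for every orthogonal projection $P$. Then there is a $\sigma$-frame $v'$ with $|v_i'-v_j'|\le6K^{3/2}|v_i-v_j|$ for all $i,j$.

*Proof.* Put $\varphi(p)=1-(1-Kp)_+^3$ and $\psi=\sqrt{\varphi'}=\sqrt{3K}(1-Kp)_+$. Let $B$ be Hermitian with eigenvalues $\beta_1\ge\dots\ge\beta_d$. For a unit vector $x$ with coordinates $x_a$ in an eigenbasis of $B$, define
$$p_x(t)=\sum_a|x_a|^2\min(1,(\beta_a-t)_+),\qquad h_x(\beta)=\Bigl(\int_{\beta-1}^\beta\psi(p_x(t))^2\,dt\Bigr)^{1/2}.$$
Put $\Psi_B(x)=h_x(B)x$. This depends continuously on $B$, and
$$|\Psi_B(x)|^2=-\int\varphi'(p_x)\,p_x'\,dt=1.$$
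We have $h_x\le\sqrt{3K}$ and $\|h_x-h_y\|_\infty\le2K\sqrt{3K}\,|x-y|$. So $\Psi_B$ is $6K^{3/2}$-Lipschitz.

Let $P_a$ project onto the first $a$ eigenvectors. If $\beta_a-\beta_{a+1}\ge1$, the same integral over $t\ge\beta_{a+1}$ gives
$$|P_a\Psi_B(x)|^2=\varphi(|P_ax|^2)\ge\min(1,K|P_ax|^2).$$

The matrix $R(B)=\sum_j\Psi_B(v_j)\Psi_B(v_j)^*-\operatorname{diag}\sigma$ is traceless, bounded, and continuous in $B$. By (8), $\operatorname{Tr}(P_aR(B))\ge0$ whenever $\beta_a-\beta_{a+1}\ge1$. Hence
$$\operatorname{Tr}(BR(B))=\sum_{a<d}(\beta_a-\beta_{a+1})\operatorname{Tr}(P_aR(B))\ge-dn.$$
For each $\varepsilon>0$, Brouwer's theorem gives $B$ with $B=-R(B)/\varepsilon$. Then $\|R(B)\|_{\rm HS}^2\le\varepsilon dn$. Take a limit point of $(\Psi_B(v_j))_j$ as $\varepsilon\to0$. $\square$

The second lemma is a form of region growing in which every cell has a small boundary.

**Lemma 6.** Let $\rho$ be a pseudometric on $[n]$, and let $r>0$ and $0<\eta\le1$. There is a partition of $[n]$, not separating points at distance zero, such that each cell $A$ has diameter at most $96r\eta^{-1}\log n$ and
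$$|\{j:\rho(j,A)<r,\ \rho(j,A^c)<r\}|\le\eta|A|.$$

*Proof.* Put $t=\eta/4$ and $\beta=t/(4r)$. Choose $m\in[0,\infty)^n$ maximizing
$$\sum_j\max_z\bigl(\log m_z-\beta\rho(j,z)\bigr)-\sum_zm_z.$$
Assign each $j$ to the least $z$ attaining its maximum. Let $A$ be a nonempty cell, assigned to $z$.

Multiplying $m_z$ by $e^u$ changes the terms with $j\in A$ by at least $u$, and does not decrease the other terms of the first sum. So $u|A|\le m_z(e^u-1)$ for all real $u$. This forces $m_z=|A|$.

For $u=t$, each boundary point outside $A$ gains at least $t/2$. For $u=-t$, each boundary point in $A$ loses at most $t/2$. Since $e^{\pm t}-1\mp t\le t^2$, each of these two sets has at most $2t|A|$ points.

Finally, the $j$th term is at least $-1$, since otherwise adding $1$ to $m_j$ would increase the objective. So $\beta\rho(j,z)\le1+\log n\le3\log n$ for $j\in A$. $\square$

## 7. Proof of Theorem 1

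**Proposition 7.** Let $x_1,\dots,x_n$ be unit vectors in a real Hilbert space. Suppose the spectrum of their Gram matrix is majorized by $\sigma\vdash n$. Then
$$\mathcal F(G,\sigma)\le C(\log n)^{19}\sum_{i<j}w_{ij}|x_i-x_j|^2.$$

To deduce Theorem 1, take an optimal $\tau$-frame $v$ with Gram matrix $X$. Put $x_j=v_jv_j^*$, in the real Hilbert space of Hermitian matrices. The Gram matrix of the $x_j$ is the entrywise product $X\circ\bar X$.

Entrywise multiplication by a positive semidefinite matrix with unit diagonal lowers the spectrum of a Hermitian matrix in the majorization order [BS]. So the spectrum of $X\circ\bar X$ is majorized by $\tau$, and hence by $\sigma$. Also $|x_i-x_j|^2=2s(v_i,v_j)$. Thus $\mathcal F(G,\sigma)\le C(\log n)^{19}\mathcal F(G,\tau)$, and Theorem 3 gives Theorem 1.

To prove the proposition, we cut the points into small pieces and apply Schur–Horn to the pieces. We then smooth the result across the cuts and correct it with Lemma 5. Let $d$ be the number of rows of $\sigma$, and put
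$$\rho(i,j)=|x_i-x_j|,\qquad\Lambda=10^6\log n,\qquad J=\lceil\log n\rceil+2,\qquad D_\ell=\Lambda^{-2\ell-2}.$$

### Step 1. Nested partitions

There are successively finer partitions $\mathcal P_0,\dots,\mathcal P_J$ such that each $Q\in\mathcal P_\ell$ has diameter at most $D_\ell$ and
$$|\partial Q|\le|Q|/\Lambda,\qquad\text{where }\partial Q=\{j:\rho(j,Q)<D_{\ell+1},\ \rho(j,Q^c)<D_{\ell+1}\}.\tag{9}$$
To construct them, let $\mathcal P_{J+1}$ consist of singletons. Given $\mathcal P_{\ell+1}$, move each point to a representative of its cell. This changes distances by at most $2D_{\ell+1}$. Then apply Lemma 6 with $r=3D_{\ell+1}$ and $\eta=1/\Lambda$.

Cells at different levels are regarded as distinct. Fix a representative $j_Q$ of each cell $Q$.

For $Q\in\mathcal P_\ell$, put $\chi_Q=(1-\rho(\cdot,Q)/D_{\ell+1})_+$. With $p=\lceil\log n\rceil$, define the partition of unity $q_Q=\chi_Q^p/\sum_{Q'\in\mathcal P_\ell}\chi_{Q'}^p$. The vector $(\chi_Q)_Q$ has $\ell_p$ norm at least $1$ and is $(e/D_{\ell+1})$-Lipschitz into $\ell_p$. Taking $p$th powers is $p$-Lipschitz from the unit ball of $\ell_p$ to $\ell_1$. Therefore
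$$\sum_{Q\in\mathcal P_\ell}|q_Q(i)-q_Q(j)|\le\Lambda\,\rho(i,j)/D_{\ell+1}.\tag{10}$$

### Step 2. At most two labels at each point

Call the cells of $\mathcal P_0$ *labels*, and order them arbitrarily. We use exponential shifts, as in [MPX]. Let $\xi_A$ be independent exponential variables of mean one, and put $h_A(j)=\xi_A-\Lambda^5\rho(j,A)$.

Let $h^{(1)}(j)$ and $h^{(3)}(j)$ be the largest and third largest of these numbers, with $h^{(3)}=-\infty$ if there are fewer than three labels. Set
$$g=\min(1,h^{(1)}-h^{(3)}),\qquad\alpha_A=\bigl(1-(h^{(1)}-h_A)/g\bigr)_+.$$
Call $A$ *active* at $j$ if $\alpha_A(j)>0$. At most two labels are active at each point, and $\max_A\alpha_A=1$. Both $g$ and $h^{(1)}-h_A$ are $2\Lambda^5$-Lipschitz, so
$$|\alpha_A(i)-\alpha_A(j)|\le4\Lambda^5\rho(i,j)/g(j).\tag{11}$$

Condition on the set of the top two labels at $j$ and on the values of all the others. Memorylessness then gives
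$$\Pr(g(j)<t)\le t^2.\tag{12}$$
Let $\mathcal G$ be the event that all $\xi_A\le\Lambda/2$ and all $g(j)\ge1/(2n)$. Then $\Pr(\mathcal G)\ge1/2$ and $\mathbb E[g(j)^{-2}1_{\mathcal G}]\le1+2\log(2n)$. The rest of the construction takes place on $\mathcal G$.

If $A$ is active at $j$, then $h_A(j)>-1$, so $\rho(j,A)<D_1$. Consequently, if two labels $A,B$ are active at $j$, then $j\in\partial A\cap\partial B$.

Call $Q\in\mathcal P_\ell$ *good* if $g(j_Q)\ge16\Lambda^5D_\ell$. No cell at level $0$ is good, and every cell at level $J$ is good. So the *maximal* good cells, those with no good ancestor, partition $[n]$. Give each maximal good cell $Q\in\mathcal P_\ell$ a label $A$ with $\alpha_A(j_Q)=1$. By (11),
$$\alpha_A(j)\ge\tfrac12\quad\text{whenever }\rho(j,Q)\le D_\ell.\tag{13}$$

Let $B_A$ be the union of the maximal good cells labelled $A$. It contains $A\setminus\partial A$ and lies within distance $D_1$ of $A$. Thus $|B_A|\ge|A|/2$ and $\operatorname{diam}B_A\le2D_0$.

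### Step 3. Schur–Horn on the pieces

Put $\bar x_j=x_{j_Q}$ for $j\in Q\in\mathcal P_J$. Let $c_A$ be the mean of $\bar x$ on $B_A$. Let $\nu_{A,k}$ be the positive eigenvalues of $\sum_{j\in B_A}(\bar x_j-c_A)(\bar x_j-c_A)^*$, with orthonormal eigenvectors $e_{A,k}$. Their sum $\nu_A$ is at most $4D_0^2|B_A|$.

We claim that the list consisting of all the numbers $|B_A|-4\nu_A$ and $4\nu_{A,k}$ is majorized by $\sigma$. Its sum is $n$. Consider its $r$ largest entries. If they include $4\nu_{A,k}$, they also include the larger entry $|B_A|-4\nu_A$. So their sum is $m-4\omega$, where $m$ is the total size of the sets $B_A$ involved and $\omega$ is the sum of the omitted eigenvalues of those sets.

Let $W$ be spanned by the $r$ corresponding vectors $c_A$ and $e_{A,k}$. Summing over these $m$ points,
$$\sum_j\operatorname{dist}(x_j,W)^2\le2\omega+2nD_J^2\le2\omega+\tfrac12.$$
The hypothesis gives $\sum_j|P_Wx_j|^2\le\sigma_1+\dots+\sigma_r$. So the integer $\delta=m-(\sigma_1+\dots+\sigma_r)$ is at most $2\omega+\frac12$. If $\delta\ge1$, this implies $\delta\le4\omega$, and if $\delta\le0$ the same inequality is trivial. This proves the claim.

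Schur–Horn now supplies real unit vectors $t_A,t_{A,k}\in\mathbb R^d$ for this list. Define
$$y_j=\sum_k\pm\langle\bar x_j-c_A,e_{A,k}\rangle\,t_{A,k}\qquad(j\in B_A),$$
with one sign for each pair $(A,k)$. For any choice of signs,
$$\sum_{j\in B_A}y_j=0,\qquad\sum_{j\in B_A}|y_j|^2=\nu_A,\qquad\operatorname{diag}\sigma=\sum_A(|B_A|-4\nu_A)t_At_A^*+4\sum_jy_jy_j^*.\tag{14}$$

For random signs and $i,j\in B_A$, Khintchine's inequality bounds the $L^q$ norm of $|y_i-y_j|$ by $\sqrt q\,|\bar x_i-\bar x_j|$. Take $q=\Lambda/e^2$ and use a union bound. We can thus fix the signs so that $|y_i-y_j|\le\sqrt\Lambda\,|\bar x_i-\bar x_j|$ within every $B_A$.

### Step 4. Smoothing

We smooth $y$ by a Whitney-type construction; compare [LN]. Define vectors $z_Q$ as follows.

- If $Q$ is a maximal good cell, $z_Q$ is the mean of $y$ on $Q$.
- If $Q$ is a proper descendant of such a cell, $z_Q$ is the mean of $y$ on $Q$ minus its mean on the parent of $Q$.
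- Otherwise, $z_Q=0$.

Then $y=\sum_Q1_Qz_Q$. Put $\tilde y=\sum_Qq_Qz_Q$. All $|y_j|$ and $|z_Q|$ are at most $2\sqrt\Lambda D_0$. Hence $|y_j|,|\tilde y_j|\le1/100$.

If $A$ is the only active label at $j$, put $b_j=t_A$. If $A<B$ are both active, put
$$b_j=\frac{\alpha_A(j)\,t_A+\mathrm i\,\alpha_B(j)\,t_B}{\alpha_A(j)+\mathrm i\,\alpha_B(j)},\qquad \mathrm i=\sqrt{-1}.$$
Because $t_A$ and $t_B$ are real, $|b_j|=1$. Set $u_j=b_j+\tilde y_j$ and $v_j=u_j/|u_j|$.

For either order of two active labels $A,B$,
$$b_j-t_A=\zeta\,(t_B-t_A)\quad\text{with }|\zeta|\le\alpha_B(j).\tag{15}$$
For $A<B$ we also have $(\alpha_A+\mathrm i\alpha_B)u_j=\alpha_A(t_A+\tilde y_j)+\mathrm i\alpha_B(t_B+\tilde y_j)$. Since $\tilde y_j$ is real, taking real and imaginary parts shows that every active label $A$ satisfies
$$|\langle u_j,t_A\rangle|\ge\alpha_A(j)/2.\tag{16}$$

We now estimate the energy. Let $\delta=\max_A|\alpha_A(i)-\alpha_A(j)|$. Then $|b_i-b_j|\le4\delta$:

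- If $\delta=1$, this is trivial.
- If at most two labels are active at $i$ and $j$ together, it follows from the formula for $b$.
- Otherwise the active pairs are $\{A,B\}$ and $\{A,B'\}$, with $\alpha_B(i),\alpha_{B'}(j)\le\delta$, and (15) applies.

By (11), $\mathbb E[|b_i-b_j|^21_{\mathcal G}]\le C\Lambda^{11}\rho(i,j)^2$.

For $Q\in\mathcal P_\ell$ with $\ell\ge1$, we have $|z_Q|\le\sqrt\Lambda D_{\ell-1}$ unless $Q$ is a maximal good cell. In that case its parent is not good. So (12) gives
$$\mathbb E[|z_Q|^21_{\mathcal G}]\le\Lambda D_{\ell-1}^2+4\Lambda D_0^2(16\Lambda^5D_{\ell-1})^2\le C\Lambda^{15}D_{\ell+1}^2.$$
The functions $q_Q$ are deterministic. By (10) and Minkowski's inequality over the $J\le\Lambda$ levels,
$$\mathbb E[|\tilde y_i-\tilde y_j|^21_{\mathcal G}]\le C\Lambda^{19}\rho(i,j)^2.$$
Since $|u_j|\ge0.99$, we can fix an outcome in $\mathcal G$ with
$$\sum_{i<j}w_{ij}|v_i-v_j|^2\le C\Lambda^{19}\sum_{i<j}w_{ij}\,\rho(i,j)^2.\tag{17}$$

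### Step 5. Verification of (8)

Fix an orthogonal projection $P$ on $\mathbb C^d$. Call $A$ *small* if $|Pt_A|\le1/10$, and then put $\kappa_A=|Pt_A|$. Otherwise call $A$ *large*, and put $\kappa_A=|(I-P)t_A|$. With $K_0=20000$, define
$$\varepsilon_j^2=|Pu_j|^2+\sum_{A:\,j\in\partial A}\kappa_A^2,\qquad f_j=\min(1,K_0\varepsilon_j^2).$$

*(i) If $A$ is large and active at $j$, then $\alpha_A(j)\le12\varepsilon_j$. In particular, $f_j=1$ if $\alpha_A(j)\ge1/2$.*

If $j\in\partial A$, then (16) gives $\alpha_A(j)/2\le|Pu_j|+2\kappa_A\le3\varepsilon_j$. Otherwise $A$ is the only active label, and $\varepsilon_j\ge|P(t_A+\tilde y_j)|\ge0.09$.

*(ii) If $A$ is small and active at $j$, then $|P(t_A+\tilde y_j)|\le25\varepsilon_j$.*

This is clear if $A$ is the only active label. If $B$ is also active, use (15). When $B$ is small, $|P(b_j-t_A)|\le\kappa_A+\kappa_B\le2\varepsilon_j$. When $B$ is large, (i) gives $|b_j-t_A|\le24\varepsilon_j$.

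By (14), $\operatorname{Tr}(P\operatorname{diag}\sigma)=\sum_AT_A$, where
$$T_A=(|B_A|-4\nu_A)|Pt_A|^2+4\sum_{j\in B_A}|Py_j|^2.$$
We claim that
$$\sum_jf_j\ge\sum_A\bigl(T_A+\tfrac12|B_A|\kappa_A^2\bigr).\tag{18}$$

**Large labels.** If $A$ is large, then $f_j=1$ on $B_A$, by (13) and (i). Also
$$T_A\le(|B_A|-4\nu_A)(1-\kappa_A^2)+4\nu_A\le|B_A|-\tfrac12|B_A|\kappa_A^2.$$
So the points of $B_A$ account for the term of $A$ in (18).

**Small labels.** Let $S$ be the union of the sets $B_A$ with $A$ small. By (14),
$$E:=\sum_{A\text{ small}}\ \sum_{j\in B_A}|P(t_A+y_j)|^2=\sum_{A\text{ small}}|B_A|\kappa_A^2+\sum_{j\in S}|Py_j|^2.$$
The small labels contribute at most $4E$ to the right side of (18).

The coefficient $q_Q(j)-1_Q(j)$ vanishes unless $j\in\partial Q$. The squares of these coefficients sum to at most $2$ at each level. Hence
$$|P(\tilde y_j-y_j)|^2\le2(J+1)\sum_{Q:\,j\in\partial Q}|Pz_Q|^2.$$
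If $f_j<1$, then (13) and (i) show that every cell in this sum with $z_Q\ne0$ lies in $S$. Orthogonality of martingale differences gives $\sum_{Q\subseteq S}|Q||Pz_Q|^2=\sum_{j\in S}|Py_j|^2$. So (9) yields
$$\sum_{j\in S:\,f_j<1}|P(\tilde y_j-y_j)|^2\le\frac{2(J+1)}\Lambda E\le\frac E4.$$

Let $j\in B_A$ with $A$ small. If $f_j<1$, then (ii) gives
$$|P(t_A+y_j)|^2\le f_j/16+2|P(\tilde y_j-y_j)|^2.$$
If $f_j=1$, then $|P(t_A+y_j)|^2\le(0.11)^2\le f_j/16$. Summing gives $E\le\frac1{16}\sum_{j\in S}f_j+E/2$. Hence $\sum_{j\in S}f_j\ge8E$, which proves (18).

**Conclusion.** By (9) and $|A|\le2|B_A|$,
$$\sum_jf_j\le\sum_j\min(1,K_0|Pu_j|^2)+\frac{2K_0}\Lambda\sum_A|B_A|\kappa_A^2.$$
We have $2K_0/\Lambda\le1/2$ and $|u_j|^2\le2$. Comparing with (18) shows that $v$ satisfies (8) with $K=2K_0$.

Lemma 5 and (17) now give a $\sigma$-frame with the required energy. This proves Proposition 7, and with it Theorem 1. $\square$
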